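\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{cor}[Theorem]{Corollary}
\numberwithin{equation}{section}

\def\Br{\mathrm{Br}}
\def\Aut{\mathrm{Aut}}
\def\Hom{\mathrm{Hom}}
\def\Ind{\mathrm{Ind}}
\def\Kom{\mathsf{Kom}}
\def\T{\mathsf{\Sigma}}
\def\P{\mathsf{P}}
\def\Q{\mathsf{Q}}
\def\R{\mathsf{R}}
\def\1{\mathbf{1}}
\def\A{\mathcal{A}}
\def\C{\mathcal{C}}
\def\D{\mathcal{D}}
\def\H{\mathcal{H}}
\def\U{\mathcal{U}}
\def\tH{{}^t\!H}
\def\la{\langle}
\def\ra{\rangle}
\def\s{\sigma}
\def\l{\lambda}
\def\ve{\varepsilon}

\title{Faithful braid group actions from Heisenberg complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
We show that the braid group actions which Cautis, Licata and Sussan attach to integrable 2-representations of a Heisenberg algebra are faithful, for every simply laced graph and in every weight above the lowest. The proof identifies the positive braids as those which act on the zig-zag category by left t-exact functors. We also prove the braid relations without integrability, together with their conjectured intertwining relation for complexes of creation functors.
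\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $D$ be a finite graph without loops or multiple edges, with vertex set $I$ and braid group $\Br(D)$. Let $B$ be its skew zig-zag algebra and $\C$ the bounded homotopy category of finitely generated graded projective $B$-modules. The indecomposable projectives $B_i$ are spherical, and their twists generate an action of $\Br(D)$ on $\C$ \cite{KS,ST,HK}.

Cautis, Licata and Sussan \cite{CLS} placed this action in a much larger family. They start with a 2-representation of the Heisenberg 2-category $\H$ of \cite{CL}, which provides categories $\D(n)$ and functors $\P_i,\Q_i$ raising and lowering $n$, and they form the complexes
\begin{equation}\label{eq:cpx}
\T_i = \Big[ \dots \to \bigoplus_{\l \vdash d} \P_i^{(\l)} \Q_i^{(\l^t)} \la -d \ra \to \dots \to \P_i\Q_i\la -1\ra \to \1 \Big].
\end{equation}
The 2-representation is called integrable if $\D(n)=0$ for $n \ll 0$. Their main theorem \cite[Theorem 1.1]{CLS} states that in this case $\s_i \mapsto \T_i\1_n$ defines a morphism
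\begin{equation}\label{eq:action}
\Br(D) \longrightarrow \Aut(\Kom(\D(n))).
\end{equation}
We determine the kernel of this morphism, and we show that the braid relations survive when integrability is dropped.

\subsection{Faithfulness}

Write $\P=\bigoplus_i \P_i$. Our main result is the following.

\begin{Theorem}\label{thm:faithful}
Consider a nonzero integrable 2-representation, for any graph $D$, and let $n_0$ be the least integer with $\D(n_0)\neq 0$. Then \eqref{eq:action} is injective for every $n>n_0$. More precisely, if $Y\in\D(n_0)$ is nonzero, then no braid other than $1$ fixes the isomorphism class of $\P^{n-n_0}Y$.
\end{Theorem}

For $n\le n_0$ the action is trivial, so the range of $n$ is optimal.

The theorem is deduced from a statement about $\C$ which is stronger than faithfulness. Give $B_i\la a\ra[b]$ the \emph{level} $-a-b$, and let $\C^{\ge m}$ consist of the objects built by extensions from those of level at least $m$. These subcategories define the linear t-structure. Let $\Br^+\subset\Br(D)$ be the submonoid generated by the $\s_i$.

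\begin{Theorem}\label{thm:positive}
For every graph $D$ and every $g\in\Br(D)$,
$$ g\,\C^{\ge0}\subset\C^{\ge0} \quad\Longleftrightarrow\quad g\in\Br^+ .$$
\end{Theorem}

So the prefix order on the whole braid group is the inclusion order on the translates of the linear t-structure. In particular, the action on $\C$ is faithful.

\subsection{The braid relations in $\H$ and the conjugation action}

Without integrability, \eqref{eq:cpx} is an infinite complex. It lies in the homotopy category $\Kom^-(\H)$ of bounded above complexes, where composition is defined. In \cite[Section 7]{CLS} a complex $\s_i(\R)$ is attached to each complex $\R$ built from the $\P_j$ and the dots and crossings between them. Conjecture 8.4 of that paper predicts that $\T_i$ intertwines $\R$ and $\s_i(\R)$.

\begin{Theorem}\label{thm:universal}
The following hold in $\Kom^-(\H)$.
\begin{enumerate}
\item The $\T_i$ satisfy the braid relations. Hence the braid monoid acts on $\Kom^-(\D(n))$ in every 2-representation, integrable or not.
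\item For every bounded above complex $\R$ built from the $\P_j$, dots and crossings, there is a natural isomorphism $\s_i(\R)\T_i\cong\T_i\R$.
\item The complex $\T_i$ is not invertible.
\end{enumerate}
\end{Theorem}

By (3), the monoid in (1) cannot be replaced by the group.

\subsection{Earlier work}

The action on $\C$ was shown to be faithful in type $A$ by Khovanov and Seidel \cite{KS}, in types $ADE$ by Brav and Thomas \cite{BT}, and in affine type $A$ by Ishii, Ueda and Uehara \cite{IUU}. In types $ADE$, positive braids were characterized homologically by Licata and Queffelec \cite{LQ}. Jensen \cite{J} studied the action of positive braids in arbitrary type. Faithfulness for all graphs is conjectured in \cite[Section 2]{BDL} and, for all Coxeter types, in \cite[Conjecture 7.10]{HL}.

The closest results are in two recent preprints of OpenAI. The first \cite{O1} proves the $K(\pi,1)$ conjecture and determines the centre of every Artin group. The second \cite{O2} adds framing vertices to the graph and shows that the projectives at such a vertex detect membership in a standard parabolic subgroup. In particular, the \emph{framed} action is faithful. Combined with the conjugation formula for twists, these results should give another route to faithfulness on $\C$ itself. To our knowledge they do not give Theorem \ref{thm:positive}.

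The general strategy of Section \ref{sec:positive} is the one used in \cite{O1,O2}: one counts generators in an extreme layer, compares the count with a harmonic vector, and lowers paths in a complex of cosets. Our local argument is different. It consists of a convex function on each apartment and a folding step (Lemma \ref{lem:fold}), and it needs no framing. The convex function is modelled on the Harder--Narasimhan polytopes of \cite{BKT}. The test for descents in Lemma \ref{lem:basic} follows \cite{BT}.

On the Heisenberg side, the complexes of Section \ref{sec:gamma} lift the wreath functor of \cite[Section 2.4]{CLS} from the Fock space to $\H$. Gonz\'alez \cite{G} studied analogues of \eqref{eq:cpx} as infinite complexes in Khovanov's Heisenberg category, where they are idempotents.

\section{Preliminaries}

The base field has characteristic zero. As in \cite{CLS}, algebras and categories are super. The shift $\la1\ra$ lowers internal degrees by one and changes parity, $[1]$ lowers cohomological degrees by one, and all signs are given by the Koszul rule.

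\subsection{Dynkin data}

We write $i\sim j$ for adjacent vertices. Let $W$ be the Coxeter group, with generators $s_i$, and let $\bar w\in\Br^+$ be the lift of a reduced word for $w\in W$. For $J\subset I$, the subgroup $W_J$ and the submonoid $\Br_J^+$ are generated by the generators indexed by $J$. The exponent sum $\ell$ equals the word length on $\Br^+$.

A subset $T\subset I$ is \emph{spherical} if $W_T$ is finite. We then write $\Delta_T$ for the lift of the longest element. Each $\s_i$ with $i\in T$ divides $\Delta_T$ on both sides, and any $b,b'\in\Br_T^+$ have a common multiple $cb=c'b'$ with $c,c'\in\Br_T^+$ \cite{BS}. All subsets with at most two elements are spherical.

\subsection{Zig-zag algebras}

The algebra $B$ is defined in \cite[Section 2.3]{CLS}. For disconnected $D$ we take the product over the components. It is a graded Frobenius algebra with idempotents $e_i$, and $B_i=Be_i$. The space $e_iBe_i$ has dimension one in each of the degrees $0$ and $2$. For $i\ne j$, the space $e_iBe_j$ is one-dimensional of degree $1$ if $i\sim j$, and is zero otherwise. Put
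$$N_i=[Be_i\otimes e_iB\to B],$$
where the map is multiplication and $B$ is in degree zero. These complexes are invertible and satisfy the braid relations in the homotopy category of bimodules \cite[Proposition 5.1]{CLS}. The action on $\C$ is $\s_i=N_i\otimes_B-$. We have
\begin{equation}\label{eq:twists}
\s_iB_i\simeq B_i\la-2\ra[1],\qquad \s_iB_j\simeq[B_i\la-1\ra\to B_j],\qquad \s_j\s_iB_j\simeq B_i\la-1\ra[1]
\end{equation}
for $j\sim i$, while $\s_iB_j=B_j$ for all other $j\neq i$.

\subsection{The 2-category $\H$}

The definition of $\H$ is invariant under translating weights, so we omit the weights from the notation. Put $\Q=\bigoplus_i\Q_i\la-1\ra$ and $B^{[d]}=B^{\otimes d}\rtimes S_d$. We use the following structure (see \cite{CL}, \cite[Section 4.1]{CLS} and \cite{BSW}).

\begin{itemize}
\item[(H1)] Dots and crossings give a faithful right action of $B^{[d]}$ on $\P^d$, with $\P e_i=\P_i$. We denote the crossing on $\P\P$ by $s$.
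\item[(H2)] $\Q$ is right adjoint to $\P$, with unit $\eta:\1\to\Q\P$ and counit $\ve:\P\Q\to\1$. Taking mates gives a left action of $B^{[d]}$ on $\Q^d$.
\item[(H3)] Let $t:\P\Q\to\Q\P$ be the mate of $s$. Then $t$ and $\eta$ give an isomorphism $\P\Q\oplus(B\otimes\1)\to\Q\P$ which respects both actions of $B$.
\end{itemize}

If $s^*$ is the crossing on $\Q\Q$, the definition of mates gives
\begin{equation}\label{eq:mates}
\begin{aligned}
(\ve\P)(\P t)&=(\P\ve)(s\Q), &\qquad (t\P)(\P\eta)&=(\Q s)(\eta\P),\\
(\Q\ve)(t\Q)&=(\ve\Q)(\P s^*), & (\Q t)(\eta\Q)&=(s^*\P)(\Q\eta).
\end{aligned}
\end{equation}

For a complex $E$ of finitely generated projective left $B$-modules we write $\P(E)=\P\otimes_BE$, so that $\P(B_i)=\P_i$. If $E$ is a complex of bimodules, then $\P(E)^d=\P^d\otimes_{B^{\otimes d}}E^{\otimes d}$ has a right action of $B^{[d]}$, with $S_d$ acting diagonally.

\section{The braid complexes in $\H$}\label{sec:gamma}

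\subsection{Moving a strand}

Let $\H^\circ\subset\H$ be generated by the dots, $s$, $\eta$ and $\ve$, and closed under sums, shifts and images of its idempotents. For a word $\R$ in $\P$ and $\Q$, define $\beta_\R:\P\R\to\R\P$ by
$$\beta_\P=s,\qquad\beta_\Q=t,\qquad\beta_{\R\R'}=(\R\beta_{\R'})(\beta_\R\R').$$

\begin{lemma}\label{lem:beta}
The map $\beta_\R$ is $B$-linear in the moving strand and natural for the 2-morphisms of $\H^\circ$. In particular it is defined for all complexes $\R$ in $\H^\circ$.
\end{lemma}
\begin{proof}
Linearity, and naturality for the dots and $s$, follow from the relations in $B^{[2]}$ and $B^{[3]}$. Naturality for $\ve$ and $\eta$ follows from the first line of \eqref{eq:mates} and $s^2=1$.
\end{proof}

\subsection{The complex $\Gamma(N)$}

Call a bounded complex $N$ of finite dimensional graded bimodules \emph{pointed} if it vanishes in positive degrees, equals $B$ in degree zero, and consists of projective bimodules in negative degrees. Write $N=B\oplus L$, with differential $d_L+f$ where $f:L\to B$. Tensor products of pointed complexes are pointed.

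For a complex $\R$, put
$$\Omega_L(\R)=\P(L)\,\R\otimes_B\Q,$$
where the tensor product uses the right action on $L$. This exists because $L$ consists of projective bimodules. For example, the bimodule $Be_i\otimes e_jB$ gives $\P_i\R\Q_j\la-1\ra$. By adjunction, maps $\Omega_L(\R)\to\R'$ correspond to $B$-linear maps $\P(L)\R\to\R'\P$.

The iterate $\Omega_L^d(\1)$ consists of $d$ nested pairs of strands, which $S_d$ permutes. Taking coinvariants, we set
$$\Gamma(N)=\bigoplus_{d\ge0}\Gamma_d,\qquad \Gamma_d=\Omega_L^d(\1)_{S_d}.$$
This sum is finite in each cohomological degree, since $L$ lies in negative degrees.

Let $\kappa_k:\Omega^d_L(\1)\to\Omega_L^{d-1}(\1)$ move the $k$th pair to the innermost position and then apply $f$ and $\ve$ to it. The map $\partial=d_L+\sum_k\kappa_k$ descends to $\Gamma(N)$. In $\partial^2$, the terms involving $d_L$ cancel because $d_L^2=0$ and $fd_L=0$. The remaining terms cancel in pairs, because $f$ is odd and the double cap is $S_2$-invariant. So $\Gamma(N)$ is a bounded above complex in $\H^\circ$.

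For $N=N_i$, the object $\Omega_L^d(\1)$ is $\P_i^d\Q_i^d\la-d\ra[d]$, with the diagonal action of $S_d$ twisted by the sign. Hence $\Gamma(N_i)$ has the same terms as \eqref{eq:cpx}. The summand indexed by $\l$ corresponds to the identity map of the Specht module $V_\l$. On restriction to $S_{d-1}$ this is the sum of the identity maps of the $V_\mu$, where $\mu$ is obtained from $\l$ by removing a box. So each component $\l\to\mu$ of $\partial$ is a nonzero multiple of the map given by inclusion and adjunction. This is the differential of \cite[Section 4.5]{CLS}, and therefore
$$\Gamma(N_i)=\T_i.$$

\subsection{Twistings}

An \emph{$N$-twisting} of a complex $\R$ in $\H^\circ$ is a $B$-linear chain map $\theta:\P(N)\R\to\R\P$ in $\H^\circ$ such that
\begin{itemize}
\item[(i)] $\theta$ restricts to $\beta_\R$ on $\P(B)\R$, and
\item[(ii)] $(\theta\P)(\P(N)\theta):\P(N)^2\R\to\R\P^2$ is $S_2$-equivariant.
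\end{itemize}
All the iterates $\theta^{(d)}:\P(N)^d\R\to\R\P^d$ are then $B^{[d]}$-linear.

Given (i), condition (ii) holds automatically on the summands where at least one factor $N$ is replaced by $B$. Indeed, on those summands it says that $\beta$ is natural with respect to $\theta$.

Let $a_\R:\Omega_L(\R)\to\R$ be adjoint to the restriction of $\theta$ to $\P(L)\R$. Let $c_\R:\Omega_L(\R)\to\R$ be adjoint to $\beta_\R\circ(\P(f)\R)$. By Lemma \ref{lem:beta}, a map $\theta$ satisfying (i) is a chain map if and only if
\begin{equation}\label{eq:recursion}
\partial_\R\, a_\R=a_\R\,\partial_{\Omega_L(\R)}+c_\R .
\end{equation}

\begin{prop}\label{prop:theta}
The complex $\Gamma=\Gamma(N)$ has an $N$-twisting $\theta:\P(N)\Gamma\to\Gamma\P$, and $\theta$ is an isomorphism of complexes.
\end{prop}
\begin{proof}
Let $a_\Gamma$ be the sum of the quotient maps $\Omega_L(\Gamma_{d-1})\to\Gamma_d$. Together with (i), this defines $\theta$. Condition (ii) holds on $\P(L)^2\Gamma$ because we took coinvariants. By the third identity in \eqref{eq:mates}, the map $\kappa_k$ for the outermost pair is $c_\Gamma$. The other terms of $\partial$ make up $\partial_{\Omega_L(\Gamma)}$. This proves \eqref{eq:recursion}.

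Iterating (H3) and using the fourth identity in \eqref{eq:mates}, we obtain an isomorphism
$$\P\Q^d\ \oplus\ \Ind_{S_{d-1}}^{S_d}(\Q^{d-1}\otimes B)\longrightarrow\Q^d\P .$$
Its first component is $\beta$, and its second is induced from $\Q^{d-1}\eta$. It respects the left action of $B^{[d]}$ and the right action of $B$.

Now apply $(\P(L)^d\otimes_{B^{\otimes d}}-)_{S_d}$. The target becomes $\Gamma_d\P$ and the second summand becomes $\P(L)\Gamma_{d-1}$. The first summand is identified with $\P\Gamma_d$ by the invertible map $\beta_{\P(L)^d}$. The resulting isomorphism $\P\Gamma_d\oplus\P(L)\Gamma_{d-1}\to\Gamma_d\P$ is $\theta$.
\end{proof}

\begin{prop}\label{prop:product}
For pointed complexes $N$ and $N'$ there is an isomorphism of complexes $\Gamma(N\otimes_BN')\cong\Gamma(N)\Gamma(N')$.
\end{prop}
\begin{proof}
Write $\Gamma=\Gamma(N)$, $\Gamma'=\Gamma(N')$, and $N''=N\otimes_BN'=B\oplus L''$. The composition
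$$\P(N\otimes_BN')\,\Gamma\,\Gamma'\xrightarrow{\ \theta\ }\Gamma\,\P(N')\,\Gamma'\xrightarrow{\ \theta'\ }\Gamma\,\Gamma'\,\P$$
is an $N''$-twisting of $\Gamma\Gamma'$. Define $\phi:\Gamma(N'')\to\Gamma\Gamma'$ recursively by taking the inclusion of $\1$ for $d=0$ and requiring
$$\phi\circ a_{\Gamma(N'')}=a_{\Gamma\Gamma'}\circ\Omega_{L''}(\phi).$$
Condition (ii) shows that $\phi$ is well defined on coinvariants. By Lemma \ref{lem:beta}, $\phi$ also intertwines the maps $c$. Hence \eqref{eq:recursion} and induction on $d$ show that $\phi$ is a chain map.

Forget the differentials. Since $L''=L\oplus(N\otimes_BL')$, we have
$$\Gamma(N'')=\bigoplus_{e\ge0}\Omega^e_{N\otimes_BL'}(\Gamma)_{S_e}.$$
For $e=0$, the map $\phi$ is the identity $\Gamma\to\Gamma\Gamma'_0$. On the $e$th summand it is therefore induced by the map
$$\Omega^e_{N\otimes_BL'}(\Gamma)\longrightarrow\Gamma\,\Omega^e_{L'}(\1)$$
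coming from $\theta^{(e)}$. This is an $S_e$-equivariant isomorphism by Proposition \ref{prop:theta}. So $\phi$ maps the $e$th summand isomorphically onto $\Gamma\Gamma'_e$.
\end{proof}

\begin{lemma}\label{lem:homotopy}
If two pointed complexes $N$ and $N'$ are homotopy equivalent, then so are $\Gamma(N)$ and $\Gamma(N')$.
\end{lemma}
\begin{proof}
Write $N=N_{\min}\oplus K$, with $N_{\min}$ minimal and $K$ contractible. No block of $B$ is a projective bimodule, since no block is semisimple. Hence $K$ lies in negative degrees and $N_{\min}$ is pointed. As $f$ vanishes on $K$, there is a decomposition of complexes
$$\Gamma(N)=\bigoplus_{e\ge0}\Omega_K^e(\Gamma(N_{\min}))_{S_e}.$$
For $e>0$ these are direct summands of contractible complexes. So $\Gamma(N)\simeq\Gamma(N_{\min})$.

The minimal complexes of $N$ and $N'$ are isomorphic. In degree zero an isomorphism between them is multiplication by a central unit of $B$. After dividing by this unit it is the identity on $B$, and it then induces $\Gamma(N_{\min})\cong\Gamma(N'_{\min})$.
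\end{proof}

\subsection{Proof of Theorem \ref{thm:universal}}

(1) The $N_i$ satisfy the braid relations up to homotopy. Apply Proposition \ref{prop:product} and Lemma \ref{lem:homotopy}.

(2) By (H1) we can write $\R=\P^d\otimes_{B^{[d]}}E$, for a complex $E$ of projective $B^{[d]}$-modules. Then
$$\s_i(\R)=\P(N_i)^d\otimes_{B^{[d]}}E .$$
Indeed, $\P(N_i)e_j=[\P_i\otimes e_iBe_j\to\P_j]$ is the complex $\s_i(\P_j)$ of \cite[Section 7]{CLS}. Up to sign conventions, the matrices listed there are those of the right action of $B$ and of the diagonal transposition. By Proposition \ref{prop:theta}, $\theta^{(d)}:\P(N_i)^d\T_i\to\T_i\P^d$ is a $B^{[d]}$-linear isomorphism of complexes. Tensoring it with $E$ gives the claim. In particular, for $d=1$,
\begin{equation}\label{eq:intertwine}
\T_i\,\P(E)\cong\P(\s_iE)\,\T_i\qquad(E\in\C).
\end{equation}

(3) Suppose that $\mathsf Z\T_i\simeq\1$, where $\mathsf Z$ lies in degrees at most $r$. By \eqref{eq:intertwine} and \eqref{eq:twists},
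$$\P_i^k\simeq\mathsf Z\T_i\P_i^k\simeq\mathsf Z\P_i^k\T_i\la-2k\ra[k].$$
For $k>r$ the right side lies in negative degrees, which forces $\P_i^k=0$. This contradicts (H1). \qed

\section{Positive braids}\label{sec:positive}

In this section we prove Theorem \ref{thm:positive}. We do not use $\H$.

\subsection{The linear t-structure}

The objects $B_i\la-r\ra[r]$ have no morphisms of negative degree between them, and their morphisms of degree zero are the scalar endomorphisms. They generate $\C$. So they are the simple objects in the heart $\A$ of a bounded t-structure, and $\A$ has finite length. We say that $B_i\la-r\ra[r]$ has \emph{type} $i$.

We write $\tH^k$ for cohomology with respect to this t-structure. For $M\in\A$, let $\dim_iM$ be the number of composition factors of type $i$. For $T\subset I$, let $\A_T$ be the Serre subcategory generated by the simple objects with type in $T$.

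The shift $\la-1\ra[1]$ is t-exact and commutes with the braid action. It follows that $gB\in\C^{\ge m}$ if and only if $g\,\C^{\ge0}\subset\C^{\ge m}$.

\begin{lemma}\label{lem:basic}
Let $i\in I$, and let $T\subset I$ be spherical.
\begin{enumerate}
\item The functor $\s_i$ preserves $\C^{\ge m}$, and $\Phi_i=\tH^0\s_i$ is left exact on $\A$. For $Y\in\C^{\ge m}$ we have $\tH^m(\s_iY)=\Phi_i\,\tH^m(Y)$.
\item For all $Y$ and $k$, the map $\tH^k(Y)\to\tH^k(\s_iY)$ has kernel and cokernel in $\A_{\{i\}}$.
\item For $M\in\A$ we have $\dim_iM+\dim_i\Phi_iM\ge\sum_{j\sim i}\dim_jM$.
\item We have $\Delta_T\A_T=\A_T[-1]$, and $\Delta_TS\in\A$ for each simple $S$ with type outside $T$.
\item Let $Y\in\C^{\ge m}$. Then $\Delta_T^{-1}Y\in\C^{\ge m}$ if and only if $\tH^m(Y)$ has no simple subobject with type in $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:twists}, $\s_i$ sends simple objects of type $i$ to $\A[-1]$ and all other simple objects to $\A$. So $\s_iM$ has cohomology only in degrees $0$ and $1$ for $M\in\A$, and (1) follows. The cone of $Y\to\s_iY$ is a sum of shifts of $B_i$, which gives (2). Checking on simple objects, we find
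$$\dim_i\tH^0(\s_iM)-\dim_i\tH^1(\s_iM)=\sum_{j\sim i}\dim_jM-\dim_iM,$$
which gives (3).

For (4), we first show by induction on $\ell(w)$ that $\bar wS\in\A$ whenever $S$ is simple of type $j$ and $ws_j>w$. If $w\neq1$, choose $k$ with $ws_k<w$. Write $w=uv$, with $v\in W_{\{j,k\}}$ and $u$ minimal in its coset. Then either $v=s_k$, or $j\sim k$ and $v=s_js_k$. In both cases $\bar vS\in\A_{\{j,k\}}$ by \eqref{eq:twists}. By induction $\bar u\A_{\{j,k\}}\subset\A$, and the claim follows.

The claim gives the second half of (4). For $j\in T$, write $\Delta_T=\bar w\s_j$. The claim then shows that $\Delta_T[1]$ sends simple objects of type $j$ into $\A$. Now $\Delta_T[1]$ is an autoequivalence of the triangulated subcategory generated by $\A_T$. It maps the bounded heart $\A_T$ into itself, hence onto itself.

Finally, $\Delta_T^{-1}Y\in\C^{\ge m}$ if and only if $\Hom(\Delta_TS[-k],Y)=0$ for all simple $S$ and all $k<m$. By (4), this group vanishes unless $k=m-1$ and $S\in\A_T$. In that case it equals $\Hom(\Delta_TS[1],\tH^mY)$. Since $\Delta_T[1]$ permutes the simple objects of $\A_T$, we obtain (5).
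\end{proof}

\subsection{Residues}

For $X\in\C$ put
$$\U_m(X)=\{g\in\Br(D): gX\in\C^{\ge m}\}.$$
This set is closed under left multiplication by $\Br^+$. A \emph{$J$-gallery} is a sequence in $\U_m(X)$ in which each term is obtained from the previous one by left multiplication by some $\s_i^{\pm1}$ with $i\in J$. A \emph{$J$-residue} is an equivalence class of elements joined by $J$-galleries. An element $g\in\U_m(X)$ is \emph{$J$-minimal} if $\s_i^{-1}g\notin\U_m(X)$ for all $i\in J$. By Lemma \ref{lem:basic}(5), this property depends only on the isomorphism class of $\tH^m(gX)$.

\begin{lemma}\label{lem:cone}
The $J$-residue of a $J$-minimal element $g_0$ is $\Br_J^+g_0$.
\end{lemma}
\begin{proof}
Let $g=bg_0$ with $b\in\Br^+_J$, and suppose that $\s_i^{-1}g\in\U_m(X)$ for some $i\in J$. We show by induction on $\ell(b)$ that $\s_i^{-1}g\in\Br^+_Jg_0$.

By minimality $b\neq1$, so $b=\s_jb'$ with $b'\in\Br_J^+$. We may assume $j\ne i$. Put $\Delta=\Delta_{\{i,j\}}$. Applying Lemma \ref{lem:basic}(5) to $\{i\}$, $\{j\}$ and $\{i,j\}$ gives $\Delta^{-1}g\in\U_m(X)$. This element is reached from $b'g_0$ by one or two downward steps inside $\U_m(X)$. By induction it lies in $\Br_J^+g_0$. Hence so does $\s_i^{-1}g=(\s_i^{-1}\Delta)\Delta^{-1}g$.
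\end{proof}

From now on we fix $m$, and residues are taken in $\U=\U_m(B)$ unless we say otherwise.

\begin{lemma}\label{lem:minimal}
If $T$ is spherical, every $T$-residue contains a $T$-minimal element.
\end{lemma}
\begin{proof}
Fix $g\in\U$. It suffices to bound the length of those $b\in\Br_T^+$ for which $b^{-1}g\in\U$. Choose $n\ge0$ with $g^{-1}\A_T\subset\C^{\ge-m-n}$. For such $b$ we have
$$b^{-1}\A_T=(b^{-1}g)g^{-1}\A_T\subset\C^{\ge-n}.$$
Let $X=\bigoplus_{i\in T}B_i$. By Lemma \ref{lem:basic}(4), $b^{-1}\Delta_T^n\in\U_0(X)$. This element is joined to $1$ by a $T$-gallery in $\U_0(X)$ passing through $\Delta_T^n$. Also $1$ is $T$-minimal in $\U_0(X)$. So $b^{-1}\Delta_T^n\in\Br_T^+$ by Lemma \ref{lem:cone}, and $\ell(b)\le n\,\ell(\Delta_T)$.
\end{proof}

For $g\in\U$ put
$$M_g=\tH^m(gB),\qquad x_i(g)=\dim_iM_g.$$
By Lemma \ref{lem:basic}(2), $x_j$ is constant on $J$-residues for $j\notin J$.

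We attach a graph $V(\rho)$ to each $J$-residue $\rho$. Its \emph{vertices of type $i\in J$} are the $(J\setminus i)$-residues contained in $\rho$. Two vertices of different types are adjacent if they intersect. This graph is connected when $|J|\ge2$. For a vertex $v$ of type $i$, let $x(v)$ be the value of $x_i$ on $v$.

If $\rho'\subset\rho$ is a residue for a subset of $J$, there is an evident map $V(\rho')\to V(\rho)$. It preserves types, adjacency and $x$. When $\rho'$ is a vertex $v$ of $V(\rho)$, its image is the set of neighbours of $v$.

\begin{lemma}\label{lem:join}
Suppose that $J=J_1\sqcup J_2$, with no edges between $J_1$ and $J_2$, and let $u,v\in V(\rho)$. If $u$ has type in $J_1$ and $v$ has type in $J_2$, they are adjacent. If both have type in $J_1$, they meet a common $J_1$-residue.
\end{lemma}
\begin{proof}
Let $i\in J_1$ and $j\in J_2$, and let $\alpha=\s_i^{\pm1}$ and $\gamma=\s_j^{\pm1}$. Suppose that $g$ and $\gamma\alpha g=\alpha\gamma g$ lie in $\U$. For $k<m$, Lemma \ref{lem:basic}(2) shows that $\dim_j\tH^k(\gamma gB)$ equals the corresponding number for $\alpha\gamma g$, and that the other multiplicities equal those for $g$. All of these vanish, so $\gamma g\in\U$.

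Thus any $J$-gallery from $u$ to $v$ can be rearranged as a $J_2$-gallery followed by a $J_1$-gallery. The first part stays inside $u$. If $v$ has type in $J_2$, the second part stays inside $v$. Both assertions follow.
\end{proof}

\subsection{Apartments and folding}

Let $\rho$ be a $J$-residue and let $\nu\in\mathbb R^J$. Extend $\nu$ to $I$ by setting $\nu_j=x_j(\rho)$ for $j\notin J$. We call $\nu$ \emph{admissible} for $\rho$ if
\begin{equation}\label{eq:admissible}
2\nu_i\le\sum_{j\sim i}\nu_j\qquad\text{for all } i\in J.
\end{equation}
For a vertex $v$ of type $i$ put $F(v)=x(v)-\nu_i$. We call $v$ \emph{negative} if $F(v)<0$ and \emph{nonpositive} if $F(v)\le0$. A path is called negative or nonpositive if all its vertices are.

Now let $T$ be spherical and let $\rho$ be a $T$-residue. By Lemmas \ref{lem:cone} and \ref{lem:minimal}, $\rho=\Br^+_Tg_0$ with $g_0$ a $T$-minimal element. Let $\mathbb E$ be the real span of the fundamental weights $\omega_i$ of $W_T$.

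Fix $g\in\rho$. To the point $w^{-1}\omega_i\in\mathbb E$, where $w\in W_T$, we attach the vertex of type $i$ containing $\bar wg$. This vertex depends only on the coset $W_{T\setminus i}w$, so it is well defined. We call this labelling the \emph{apartment} of $g$. Let $F_g:\mathbb E\to\mathbb R$ be the function which is linear on each Weyl chamber and agrees with $F$ at the labelled points.

\begin{lemma}\label{lem:fold}
Suppose that $\nu$ is admissible for $\rho$.
\begin{enumerate}
\item Each $F_g$ is convex.
\item Suppose that the segment between two labelled points misses the origin, and that $F_g\le0$ (resp.\ $F_g<0$) on it. Then the corresponding vertices are joined by a nonpositive (resp.\ negative) path.
\item Suppose that $b\in\Br_T^+$ is not the lift of an element of $W_T$. Then there are $g\in\rho$, $w\in W_T$ and $i\in T$, with $w'=ws_i<w$, such that $bg_0=\bar wg$ and $M_{\bar w'g}$ embeds in $M_{\bar wg}$. Moreover $\bar w'g=b'g_0$, with $b'\in\Br_T^+$ of length $\ell(b)-1$.
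\item Any two negative vertices are joined by a negative path. If there is a negative vertex, there is one in the apartment of $g_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) It is enough to check convexity across each wall. Let $s_iw>w$ and put $h=\bar wg$. We have $\omega_i+s_i\omega_i=\sum_{j\in T,\,j\sim i}\omega_j$. So convexity across the corresponding wall means that
$$x_i(h)+x_i(\s_ih)-2\nu_i\ \ge\sum_{j\in T,\ j\sim i}\big(x_j(h)-\nu_j\big).$$
This follows from Lemma \ref{lem:basic}(3) and \eqref{eq:admissible}.

(2) Each point of the segment lies in the relative interior of a unique nonzero face of the Weyl fan. Since $F_g$ is linear on that face, one of the labelled points spanning it is nonpositive (resp.\ negative). The segment passes through finitely many faces, and consecutive ones are nested. The vertices attached to a single face are pairwise adjacent. Choosing one suitable vertex in each face gives the path.

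(3) Take a positive word for $b$, and let $\bar w$ be its longest reduced prefix. Then $b=\bar w\s_ib''$ with $b''\in\Br_T^+$ and $w'=ws_i<w$. Put $g=\s_ib''g_0$.

Since $\s_i^{-1}g\in\U$, the object $M_g$ has no simple subobject of type $i$. By Lemma \ref{lem:basic}(2), the map $M_g\to M_{\s_ig}$ is injective. Now apply the left exact functors $\Phi_j$ along a reduced word for $w'$. This gives an embedding of $M_{\bar w'g}$ in $M_{\bar w'\s_ig}=M_{\bar wg}$. The last assertion holds with $b'=\bar w'\s_ib''$.

(4) Two negative vertices in one apartment are joined by a negative path. Indeed, $F_g<0$ on the segment between them by (1), so the segment misses the origin and (2) applies.

Now let $v$ be a negative vertex of type $l$ containing $bg_0$. If $b$ is the lift of an element of $W_T$, then $v$ is in the apartment of $g_0$. Otherwise use (3), and let $v'$ be the vertex of type $l$ containing $\bar w'g$. Then $F(v')\le F(v)<0$, and both vertices are in the apartment of $g$. By induction on $\ell(b)$, the vertex $v$ is joined by a negative path to the apartment of $g_0$.
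\end{proof}

\subsection{Sublevel sets}

Call a path \emph{strict} if all its vertices, except possibly the last one, are negative.

\begin{prop}\label{prop:sublevel}
Let $J\subset I$ be arbitrary, let $\rho$ be a $J$-residue, and let $\nu$ be admissible for $\rho$. If $u$ is a negative vertex and $v$ is a nonpositive vertex, there is a strict path from $u$ to $v$.
\end{prop}
\begin{proof}
We use induction on $|J|$. If $z$ is a vertex of type $l$ with $F(z)=0$, the restriction of $\nu$ to $J\setminus l$ is admissible for the residue $z$. So the inductive hypothesis gives the following.
\begin{itemize}
\item[$(*)$] If $F(z)=0$, there is a strict path from any negative neighbour of $z$ to any nonpositive neighbour of $z$.
\end{itemize}
Take a nonpositive path starting at $u$, and apply $(*)$ repeatedly to its first interior vertex with $F=0$. This produces a strict path with the same ends. It therefore suffices to join $u$ to $v$ by a nonpositive path.

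\smallskip
{\bf Case 1: $J$ is disconnected.} Write $J=J_1\sqcup J_2$ as in Lemma \ref{lem:join}, with both parts nonempty and the type of $u$ in $J_1$. Either $u$ and $v$ are adjacent, or they both come from one $J_1$-residue. The restriction of $\nu$ is admissible for that residue, since there are no edges between $J_1$ and $J_2$. So the inductive hypothesis applies.

\smallskip
{\bf Case 2: $J$ is connected and not spherical.} The Cartan matrix of $J$ is not positive definite. By the Perron--Frobenius theorem there is $\delta\in\mathbb R_{>0}^J$ with
\begin{equation}\label{eq:delta}
2\delta_i\le\sum_{j\in J,\ j\sim i}\delta_j\qquad(i\in J).
\end{equation}
Give a vertex $z$ of type $i$ the height $F(z)/\delta_i$. Since $x$ takes integer values, any bounded interval contains only finitely many heights.

Choose a path from $u$ to $v$, and suppose that its maximal height $c$ is positive. The first vertex $z$ of height $c$ is interior. Its predecessor has height less than $c$, and its successor has height at most $c$. The vector $\nu+c\delta$ is admissible by \eqref{eq:delta}, so we can use $(*)$ for this vector to bypass $z$. This removes one vertex of height $c$ and introduces only vertices of smaller height. After finitely many steps the path is nonpositive.

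\smallskip
{\bf Case 3: $J=T$ is spherical.} Write $\rho=\Br_T^+g_0$ as above. We first note the following.
\begin{itemize}
\item[$(**)$] If the nonpositive vertex $v$ lies in an apartment which contains a negative vertex, then $v$ is joined to $u$ by a nonpositive path.
\end{itemize}
Indeed, by convexity $F_g<0$ on the segment between the two labelled points, except possibly at the end corresponding to $v$. So the segment misses the origin, and Lemma \ref{lem:fold}(2),(4) applies.

Let $v$ have type $l$. Choose $b\in\Br^+_T$ of least length with $bg_0\in v$. Then $bg_0$ is $(T\setminus l)$-minimal, because $\rho=\Br_T^+g_0$. We argue by induction on $\ell(b)$. If $b$ is the lift of an element of $W_T$, we are done by $(**)$ and Lemma \ref{lem:fold}(4).

Otherwise take $g,w,w',i$ as in Lemma \ref{lem:fold}(3). In the apartment of $g$, the vertex $v$ is attached to $p=w^{-1}\omega_l$. Let $v'$ be the vertex attached to $p'=s_ip$, which is the vertex of type $l$ containing $\bar w'g$. Then $F(v')\le F(v)\le0$. By induction, $v'$ is joined to $u$ by a nonpositive path. If the segment from $p$ to $p'$ misses the origin, Lemma \ref{lem:fold}(1),(2) joins $v$ to $v'$ and we are done.

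It remains to treat the case $p'=-p$, in which $p$ is a multiple of the simple root $\alpha_i$. Convexity gives $F_g(p)+F_g(-p)\ge0$, so both values are zero. Since $F_g$ is convex and positively homogeneous, $F_g(y+tp)\le F_g(y)$ for all $y\in\mathbb E$ and all real $t$. So $F_g$ is invariant under translation along $\alpha_i$, and hence under $s_i$.

It follows that $x_j(\bar w'g)=x_j(\bar wg)$ for all $j$. The embedding of $M_{\bar w'g}$ in $M_{\bar wg}$ is therefore an isomorphism. As $\bar wg=bg_0$ is $(T\setminus l)$-minimal, so is $\bar w'g$. In particular $w'$ is the shortest element of $W_{T\setminus l}w'$.

Now $F(v')=0$, and the path from $u$ to $v'$ can be made strict. So $v'$ has a negative neighbour. Apply Lemma \ref{lem:fold}(4) to the $(T\setminus l)$-residue $v'$, whose minimal element is $\bar w'g$. We obtain a negative vertex containing $\bar w_1\bar w'g$ for some $w_1\in W_{T\setminus l}$. Since $\bar w_1\bar w'=\overline{w_1w'}$, this vertex lies in the apartment of $g$. So $(**)$ applies to $v$.
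\end{proof}

\subsection{Proof of Theorem \ref{thm:positive}}

Call $g\in\U$ \emph{null} if $M_g=0$. The null elements are exactly those of $\U_{m+1}(B)$.

\begin{prop}\label{prop:null}
Let $\rho$ be a $J$-residue which contains a null element.
\begin{enumerate}
\item Every vertex $v\in V(\rho)$ with $x(v)=0$ contains a null element.
\item Any two null elements of $\rho$ are joined by a $J$-gallery of null elements.
\end{enumerate}
\end{prop}
\begin{proof}
Note that $x_j(\rho)=0$ for $j\notin J$. Suppose first that $J$ is spherical. If $v$ has type $l$ and $x(v)=0$, then $M_g\in\A_{J\setminus l}$ for $g\in v$. By Lemma \ref{lem:basic}(1),(4), the element $\Delta_{J\setminus l}g\in v$ is null. This proves (1). Any two elements of $\rho=\Br_J^+g_0$ have a common positive multiple, and positive multiples of null elements are null. This proves (2).

For $J$ not spherical we use induction on $|J|$. Fix a null element $z\in\rho$. We claim that the vertices with $x(v)=0$ span a connected subgraph. If $J$ is disconnected, this follows from Lemma \ref{lem:join}, since $z$ lies in such a vertex of every type. If $J$ is connected, take $\delta$ as in \eqref{eq:delta}, scaled so that all $\delta_i<1$. Then $\nu=\delta$ is admissible. For this $\nu$, the negative vertices and the nonpositive vertices are both exactly those with $x(v)=0$. So the claim follows from Proposition \ref{prop:sublevel}.

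Call a vertex \emph{good} if it contains a null element which is joined to $z$ by a $J$-gallery of null elements. The vertices containing $z$ are good. Let $v$ be good, and apply the inductive hypothesis to the residue $v$. By (2), every null element of $v$ is joined to $z$. By (1), every neighbour $v'$ of $v$ with $x(v')=0$ contains a null element of $v$, so $v'$ is good.

By the claim, all vertices with $x(v)=0$ are good. This proves (1). It also proves (2), because every null element lies in such a vertex.
\end{proof}

We can now prove the theorem. Positive braids preserve $\C^{\ge0}$ by Lemma \ref{lem:basic}(1). Conversely, let $g\in\U_0(B)$. A word for $g$ gives an $I$-gallery from $1$ to $g$ in $\U_m(B)$, for some $m\le0$. If $m<0$, both ends are null, and Proposition \ref{prop:null}(2) gives such a gallery in $\U_{m+1}(B)$.

Repeating this, we find that $g$ lies in the $I$-residue of $1$ in $\U_0(B)$. The element $1$ is $I$-minimal there, since $B$ has simple subobjects of every type. By Lemma \ref{lem:cone}, $g\in\Br^+$. \qed

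\section{Faithfulness in integrable 2-representations}

We first restate faithfulness on $\C$ in terms of the ordinary cohomology $H^*$ of a complex of modules.

\begin{cor}\label{cor:degreezero}
If $H^j(gB)=0$ for all $j\ne0$, then $g=1$.
\end{cor}
\begin{proof}
Both $B$ and $\Br(D)$ are products over the components of $D$, so we may assume that $D$ is connected. Since $B$ is self-injective, $gB$ is homotopy equivalent to a projective module in degree zero. As $g$ is an equivalence, $gB_i\simeq B_{\pi(i)}\la a_i\ra$ for some permutation $\pi$ and integers $a_i$.

Nonzero maps between projectives at distinct vertices have degree exactly one. Hence $a_i=a_j$ whenever $i\sim j$, and all the $a_i$ equal one integer $a$. Replacing $g$ by $g^{-1}$ if necessary, we may assume $a\le0$. Then $gB\in\C^{\ge0}$, so $g\in\Br^+$ by Theorem \ref{thm:positive}.

If $g\neq1$, write $g=g'\s_i$ with $g'\in\Br^+$. Then $gB_i\simeq g'B_i\la-2\ra[1]$ has cohomology only in negative degrees, which is a contradiction.
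\end{proof}

\subsection{Proof of Theorem \ref{thm:faithful}}

Write $\T_g$ for the image of $g$ under \eqref{eq:action}, and put $k=n-n_0\ge1$. Applying \eqref{eq:intertwine} to $\s_i^{-1}E$ gives the same relation for $\T_i^{-1}$. Hence $\T_g\P(E)\cong\P(gE)\T_g$ for all $g\in\Br(D)$ and $E\in\C$. Since $\Q Y=0$, we have $\T_gY\simeq Y$. Therefore
$$\T_g\P^kY\simeq\P(E)^kY,\qquad\text{where } E=gB.$$

By (H3) there is an isomorphism of complexes $\Q\P(E)\cong\P(E)\Q\oplus(E\otimes\1)$, where in the last term $E$ is regarded as a complex of graded vector spaces. Using this repeatedly, together with $\Q Y=0$, we obtain
$$\Q^k\T_g\P^kY\ \simeq\ (E^{\otimes k}\otimes Y)^{\oplus k!}\ \simeq\ (H^*(E)^{\otimes k}\otimes Y)^{\oplus k!}.$$
The last complex has zero differential.

Suppose that $\T_g\P^kY\simeq\P^kY$. Then this complex is homotopy equivalent to $\Q^k\P^kY$, which is concentrated in degree zero. Homotopy equivalent complexes with zero differential have isomorphic terms. So $H^j(E)^{\otimes k}\otimes Y=0$ for $j\ne0$. As $Y\ne0$, we get $H^j(E)=0$ for $j\neq0$, and $g=1$ by Corollary \ref{cor:degreezero}. \qed

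\section{Some remarks}

\subsection{Other zig-zag algebras}
Section \ref{sec:positive} uses only the graded dimensions of the spaces $e_iBe_j$ and the action of $\Br(D)$ by the twists \eqref{eq:twists}. So Theorem \ref{thm:positive} holds, with the same proof, for the ordinary zig-zag algebra of \cite{HK}. We have not treated the algebras of \cite{HL} for Coxeter types which are not simply laced.

\subsection{The conjugation action}
Conjecture 8.4 of \cite{CLS} is phrased for all 1-morphisms of $\Kom(\H)$, but $\s_i(\R)$ is defined there only for complexes built from the $\P_j$, dots and crossings. This is the setting of Theorem \ref{thm:universal}(2). In an integrable 2-representation, taking adjoints determines $\T_i\Q_j\T_i^{-1}$ as well, and hence the conjugate of every word in the $\P_j$ and $\Q_j$. We do not give a formula for complexes whose differentials involve cups and caps.

\end{document}
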